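\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\bfi}{{\bf i}}
\newcommand{\one}{{\bf 1}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Localization for Point Interactions with Arbitrary Disorder]{Random Point Interactions with Arbitrary Disorder in Two and Three Dimensions}
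\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Laplacian on $\R^2$ and $\R^3$ with a point interaction at each site of the integer lattice. The coupling constants are independent, identically distributed, and bounded below. We prove that every such law other than a point mass produces pure point spectrum near the bottom of the spectrum, with exponentially decaying eigenfunctions and strong dynamical localization. This covers Bernoulli couplings and lattices with randomly missing scatterers. The proof rests on a quantitative unique continuation principle for point interactions and on a Wegner estimate that requires no regularity of the law.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
In dimensions two and three, a point interaction is not a potential, even in the sense of quadratic forms. Following Berezin and Faddeev \cite{BF}, it is defined as a self-adjoint extension of the Laplacian; the standard reference is \cite{AGHH}. A lattice of such interactions with independent coupling constants is the multidimensional random Kronig--Penney model.

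On the line, Delyon, Simon, and Souillard \cite{DSS} proved localization when the law of the couplings has a regular absolutely continuous part. Damanik, Fillman, Helman, Kesten, and Sukhtaiev \cite{DFHKS} removed the regularity assumption and showed that any genuine randomness localizes. Their proof is based on transfer matrices. In $\R^2$ and $\R^3$, the localization results of Boutet de Monvel and Grinshpun \cite{BG} and of Hislop, Kirsch, and Krishna \cite{HKK05,HKK20} require a regular law. To our knowledge, none is available for a lattice of point interactions with a two-valued coupling constant.

Singular laws in higher dimensions have been treated for bounded potentials on $\R^d$ by Bourgain and Kenig \cite{BK} and Germinet and Klein \cite{GK}. For the nearest-neighbor model on $\Z^d$ they have been treated by Ding and Smart \cite{DS}, Li and Zhang \cite{LZ}, and, in general dimension, Li, Liu, and Zhang \cite{LLZ}. These results do not apply here. Point interactions reduce to a lattice operator, but its hopping has infinite range. Bernoulli models with long-range hopping have been studied on $\Z$ in \cite{LSZ2}. Moreover, the disorder sees a wave only at the lattice points. The functions $\sin(\pi x_1)e^{-\lambda x_2}$, $\lambda>\pi$, solve the free equation at negative energy and vanish at all of these points.

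The purpose of this paper is to prove localization near the bottom of the spectrum in $\R^2$ and $\R^3$ with no regularity assumption. There are two main ingredients.

The first is a deterministic unique continuation principle, Theorem~\ref{t:UC}. In one lattice direction, we write the symbol of the hopping as a quotient of two entire functions whose Fourier coefficients decay like $e^{-c|h|^{3/2}}$. We then show that a solution loses at most a factor $e^{C\Delta^{7/5}}$ over a distance $\Delta$. Because $7/5<3/2$, the equation behaves like one of finite range at the precision that matters. The proof uses complex quasi-momenta, as in Thomas \cite{Th}, and logarithmic convexity, in the spirit of Agmon and Nirenberg \cite{AN} and Meshkov \cite{Me}.

The second is a Wegner estimate, Theorem~\ref{t:W}. We reveal the disorder layer by layer and show that each layer has a definite chance of lowering the multiplicity of a resonance. The use of unique continuation in a Wegner estimate is due to \cite{BK}. Moving eigenvalues by means of successively more distant sites is an idea of Imbrie \cite{Im}; see also \cite{LSZ1}. Tracking a corank while randomness is revealed is familiar from random matrix theory \cite{CTV}. The rest of the proof is a multiscale analysis in the manner of \cite{FS,vDK}, with a passage from fixed to variable energy modeled on \cite{ETV,Ch}. We give it in full.

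\subsection{Main result}
Let $d\in\{2,3\}$. For $E=-\kappa^2<0$, let $G_E$ be the convolution kernel of $(-\Delta-E)^{-1}$ and define $c_E$ as follows:
\begin{align*}
G_E(x)&=\frac{e^{-\kappa|x|}}{4\pi|x|},& c_E&=\frac{\kappa}{4\pi}&&(d=3),\\
G_E(x)&=\frac{K_0(\kappa|x|)}{2\pi},& c_E&=\frac{\log(\kappa/2)+\gamma_{\rm Euler}}{2\pi}&&(d=2).
\end{align*}
Let $T_E$ be convolution on $\ell^2(\Z^d)$ with the kernel $T_E(0)=c_E$, $T_E(j)=-G_E(j)$ for $j\ne0$. Define the bounded operator $\cG_E:\ell^2(\Z^d)\to L^2(\R^d)$ by $\cG_Eq=\sum_jq_jG_E(\cdot-j)$.

Let $\omega=\{\alpha_j\}_{j\in\Z^d}$ be a sequence in $\R\cup\{+\infty\}$ that is bounded below, and put $Y=\{j:\alpha_j<\infty\}$. The Hamiltonian with point interactions of strengths $\alpha_j$ is given by
\begin{equation}\label{dom}
\begin{split}
&\dom(H_\omega)=\big\{u_0+\cG_Eq:\ u_0\in H^2(\R^d),\ q\in\ell^2(Y),\\
&\hspace{4.2cm} u_0(j)=\alpha_jq_j+(T_Eq)_j\text{ for }j\in Y\big\},\\
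&(H_\omega-E)(u_0+\cG_Eq)=(-\Delta-E)u_0 .
\end{split}
\end{equation}
This operator is self-adjoint and does not depend on the choice of $E<0$; see \cite[Chapters III.1 and III.4]{AGHH}. The value $\alpha_j=\infty$ means that there is no scatterer at $j$.

\begin{hypothesis}\label{hyp}
The $\alpha_j$ are independent with common law $\mu$ on $\R\cup\{+\infty\}$. The law $\mu$ is not a point mass, and $\alpha_-:=\inf\supp\mu>-\infty$.
\end{hypothesis}

The function $\alpha_-+c_E-\sum_{j\ne0}G_E(j)$ decreases strictly from $+\infty$ to $-\infty$ on $(-\infty,0)$. We denote its zero by $E_0$. We write $\chi_x$ for the indicator of the unit cube centered at $x\in\Z^d$.

\begin{theorem}\label{main}
Assume Hypothesis~\ref{hyp}. There are $\delta,m,\theta,C>0$ such that the following assertions hold for $I=[E_0,E_0+\delta]$.
\begin{enumerate}
\item[\rm(i)] Almost surely, $\inf\sigma(H_\omega)=E_0$ and $I\subset\sigma(H_\omega)$.
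\item[\rm(ii)] Almost surely, $H_\omega$ has pure point spectrum in $I$, and every eigenfunction $\psi$ with eigenvalue in $I$ satisfies $\|\chi_x\psi\|\le C_\psi e^{-m|x|}$.
\item[\rm(iii)] For all $x,y\in\Z^d$,
\[
\bE\Big[\sup_{|f|\le1}\|\chi_xf(H_\omega)\one_I(H_\omega)\chi_y\|\Big]\le Ce^{-|x-y|^\theta},
\]
where $f$ ranges over Borel functions. In particular, for all $p>0$ and all compact $\mathcal K\subset\R^d$,
\[
\bE\Big[\sup_{t\in\R}\big\||X|^pe^{-\bfi tH_\omega}\one_I(H_\omega)\one_{\mathcal K}\big\|\Big]<\infty .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
(1) The theorem applies to binary alloys, where $\alpha_j$ takes two finite values. It also applies to identical scatterers placed on a Bernoulli random subset of $\Z^d$, where $\alpha_j\in\{\alpha,\infty\}$. No smallness or largeness condition is imposed on the values or on their probabilities.

(2) If $\mu$ is a point mass, the operator is periodic and has absolutely continuous spectrum near its bottom \cite{AGHH}. Near the bottom of the spectrum, one therefore has the same dichotomy as the one found on the line in \cite{DFHKS}. We make no assertion about higher energies.
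\end{remark}

\section{Lattice Setup and Unique Continuation}

\subsection{Lattice Setup}
Distances between lattice sites are measured in the maximum norm, and $\Lambda_r(x)=\{z\in\Z^d:|z-x|\le r\}$. Constants $c,C>0$ depend only on $d$ and $\mu$ unless we say otherwise. All energies lie in $I_0=[E_0-1,E_0/2]$.

Fix $a$ so large that $a+\alpha_-\ge1$ and $a-T_E\ge1$ for $E\in I_0$. Put
\[
v_j=(a+\alpha_j)^{-1}\in[0,1],\qquad B_E=a-T_E,\qquad K_E=B_E^{-1},\qquad M_E=K_E-v .
\]
We drop the subscript $E$ when the energy is fixed. The $v_j$ are i.i.d.\ and not constant. Hence there are $\delta_0,p_0>0$ with
\begin{equation}\label{nondeg}
\bP(|v_0-s|\ge\delta_0)\ge p_0\quad\text{for every }s\in\R .
\end{equation}
The symbol of $B_E$ is analytic and bounded away from zero in a complex neighborhood of the real momenta. So there is $m_0\in(0,1)$ with
\begin{equation}\label{Kdecay}
\sum_ze^{m_0|z|}\big(|K_E(z)|+|\partial_EK_E(z)|\big)\le C .
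\end{equation}

Let $b_j=b(\cdot-j)$, where $b$ is a smooth real function supported in $\{|x|<1/2\}$ with $b(0)=1$. Since $(-\Delta-E)\cG_Eq=\sum_jq_j\delta_j$,
\begin{equation}\label{charge}
q_j=\langle(-\Delta-E)b_j,\cG_Eq\rangle .
\end{equation}
In particular $\|\cG_Eq\|\ge c\|q\|$. Differentiating the kernels gives $\partial_EB_E=\cG_E^*\cG_E$, and therefore
\begin{equation}\label{mono}
\partial_EK_E=-K_E\cG_E^*\cG_EK_E\le-c .
\end{equation}

\begin{lemma}\label{l:red}
If $H_\omega\psi=E\psi$ with $E\in I_0$, then $\psi=\cG_E(vg)$ for some $g\in\ell^2(\Z^d)$ with $M_Eg=0$. If $\{\psi_k\}$ is an orthonormal family of such eigenfunctions, the corresponding vectors satisfy $\sum_k|g_k(z)|^2\le C$ for all $z$.
\end{lemma}

\begin{proof}
In \eqref{dom} we must have $u_0=0$. Thus $\psi=\cG_Eq$, with $q_j/v_j=(B_Eq)_j$ on $Y$ and $q=0$ off $Y$. For $g=B_Eq$ this says $K_Eg=q=vg$. By \eqref{charge} and Bessel's inequality, $\sum_k|q_k(z)|^2\le C$. The kernel of $B_E$ has a summable majorant independent of $E$, so the same bound holds for $g_k$.
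\end{proof}

We also work on the torus $\T_N=(\Z/N\Z)^d$, with distance $|\cdot|_N$. Functions on $\T_N$ are identified with periodic functions on $\Z^d$. This defines the action of $K$, and of $M$ for periodic $v$.

\subsection{Factorization of the Symbol}
Write lattice sites as $x=(x',t)$ with $x'\in\Z^{d-1}$ and $t\in\Z$. Let $(p,k)$ be the dual variables, and put
\[
\lambda_n=\lambda_n(p)=\big(|p+2\pi n|^2+\kappa^2\big)^{1/2},\qquad n\in\Z^{d-1},
\]
with the Euclidean norm. For every real $p$ and every $s\ge0$,
\begin{equation}\label{count}
\#\{n:\lambda_n\in[s,s+1]\}\le C(1+s)^{d-2}.
\end{equation}
For $t\ne0$, Poisson summation gives $\sum_{x'}G_E(x',t)e^{-\bfi p\cdot x'}=\sum_ne^{-\lambda_n|t|}/(2\lambda_n)$. Summing against $e^{-\bfi kt}$, we find the symbol
\begin{equation}\label{symbol}
B(p,k)=B_0(p)+\sum_n\frac1{2\lambda_n}\Big(\frac1{e^{\lambda_n+\bfi k}-1}+\frac1{e^{\lambda_n-\bfi k}-1}\Big),
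\end{equation}
where $B_0$ is bounded. This function is meromorphic in $k\in\C$. Define
\[
P(p,k)=\prod_n(1-e^{-\lambda_n-\bfi k})(1-e^{-\lambda_n+\bfi k}),\qquad A(p,k)=P(p,k)B(p,k).
\]
The same letters denote the corresponding operators. They are multipliers in $p$ and convolutions in $t$, with coefficients $P_h(p)$ and $A_h(p)$, $h\in\Z$.

\begin{lemma}\label{l:fact}
Uniformly in real $p$,
\[
|P_h|+|A_h|\le Ce^{-c|h|^{3/2}},\qquad |(A^{-1})_h|\le Ce^{-c|h|}.
\]
\end{lemma}

\begin{proof}
Both $P$ and $A$ are entire and $2\pi$-periodic in $k$, since $P$ cancels each denominator in \eqref{symbol}. On the line $\operatorname{Im}k=\tau$ they are bounded by
\[
Ce^{|\tau|}\prod_n(1+e^{|\tau|-\lambda_n})^2\le\exp\big(C(1+|\tau|)^3\big),
\]
by \eqref{count}. Shifting the contour to $|\tau|=c'|h|^{1/2}$ with $c'$ small gives the first bound. The second holds because $|P|\ge c$ and $|B|\ge1/2$ in a fixed strip about the real axis.
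\end{proof}

If $q=Kg$, then $Pg=Aq$. Hence, for any cutoff $\chi=\chi(t)$, the function $s:=P(\chi g)-A(\chi q)$ satisfies
\begin{equation}\label{cut}
s(t)=\sum_h\big(\chi(t-h)-\chi(t)\big)\big(P_hg(t-h)-A_hq(t-h)\big).
\end{equation}

We next describe $B$ at large imaginary $k$. For large $\sigma$, put $\gamma=\sigma$ if $d=3$ and $\gamma=\log\sigma$ if $d=2$.

\begin{lemma}\label{l:reg}
Let $\sigma$ be large. There is a Borel set of pairs $(p,\tau)$, $\tau\in[\sigma,2\sigma]$, called regular, with the following properties.
\begin{enumerate}
\item[\rm(a)] If $(p,\tau)$ is regular and $\operatorname{Im}k=\tau$, then
\[
\re B(p,k)\le-c\gamma,\qquad|B(p,k)|\le C\gamma,\qquad|P(p,k)|\ge e^{-C\sigma\log\sigma}.
\]
\item[\rm(b)] For each $p$ and each interval of length at most one in $[\sigma,2\sigma]$, the $\tau$ in that interval for which $(p,\tau)$ is not regular have measure at most $C\sigma^{-1}\log\sigma$.
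\end{enumerate}
\end{lemma}

\begin{proof}
Put
\[
\Gamma=\sum_{\lambda_n<\tau}\frac1{2\lambda_n},\qquad\Xi=\sum_n\frac1{2\lambda_n(e^{|\lambda_n-\tau|}-1)} .
\]
Comparison with an integral gives $c_1\gamma\le\Gamma\le C\gamma$. The fraction $(e^{\lambda_n+\bfi k}-1)^{-1}$ differs from $-1$ if $\lambda_n<\tau$, and from $0$ if $\lambda_n>\tau$, by at most $(e^{|\lambda_n-\tau|}-1)^{-1}$. The remaining terms of \eqref{symbol} have a bounded sum. Thus $|B+\Gamma|\le C+\Xi$.

Call $(p,\tau)$ regular if $\Xi\le c_1\gamma/4$ and $|\lambda_n-\tau|\ge\sigma^{-3}$ for all $n$. The bounds on $B$ follow. In $P$, the factors $1-e^{-\lambda_n+\bfi k}$ have a product of modulus at least $c$. Also $|1-e^{-\lambda_n-\bfi k}|\ge|e^{\tau-\lambda_n}-1|$. This is at least $1$ if $\lambda_n<\tau-1$, and at least $\sigma^{-3}/2$ for the $O(\sigma)$ indices with $|\lambda_n-\tau|\le1$. The factors with $\lambda_n>\tau+1$ have a product of modulus at least $e^{-C\sigma}$. This proves (a).

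In an interval of length at most one, the condition $|\lambda_n-\tau|\ge\sigma^{-3}$ removes measure at most $C\sigma^{-2}$. By \eqref{count}, the integral of $\Xi$ over the rest of the interval is at most $C\sigma^{d-3}\log\sigma$. Markov's inequality gives (b).
\end{proof}

\subsection{Unique Continuation}
For functions on $(\Z/N\Z)^{d-1}\times\Z$, let $\|g\|_\tau=\|e^{\tau t}g\|_{\ell^2}$, with inner product $\langle\cdot,\cdot\rangle_\tau$. The variable $p$ now takes finitely many values. The constants below do not depend on $N$.

\begin{lemma}\label{l:carl}
Let $\Delta$ be large and $\sigma=\Delta^{2/5}$. Suppose that $g,q,f$ are supported in $0\le t<\Delta$ and that $q=vg+f$ with $v\ge0$. Put $s=Pg-Aq$. Then there is $\tau\in[\sigma,2\sigma]$ such that
\[
\|g\|_\tau\le e^{\sigma^2}\big(\|s\|_\tau+\|f\|_\tau\big).
\]
\end{lemma}

\begin{proof}
We first choose $\tau$ so that $g$ and $q$ have little mass at irregular momenta. Assume that both are nonzero; if one vanishes, omit it from this choice. For $u\in\{g,q\}$, let $\hat u(p,t)$ be the unitary Fourier transform in $x'$. Put
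\[
F_u(\tau)=\log\|u\|_\tau^2,\qquad\pi^u_\tau(p,t)=e^{2\tau t-F_u(\tau)}|\hat u(p,t)|^2 .
\]
Each $\pi^u_\tau$ is a probability distribution. The function $F_u$ is convex, and $0\le F_u'\le2\Delta$.

The interval $[\sigma,2\sigma]$ contains at least $\sigma^{7/4}/2$ nonoverlapping intervals of length $\sigma^{-3/4}$. On one of them, say $[\tau_0,\tau_1]$, the function $F_g'+F_q'$ increases by at most $8\Delta\sigma^{-7/4}=8\sigma^{3/4}$. On this interval each $F_u$ lies within $8$ of its chord. Consequently, for $\tau=(1-r)\tau_0+r\tau_1$ with $0\le r\le 1$,
\[
\pi^u_\tau\le e^8(\pi^u_{\tau_0})^{1-r}(\pi^u_{\tau_1})^r\le e^8(\pi^u_{\tau_0}+\pi^u_{\tau_1}).
\]
Average over $\tau\in[\tau_0,\tau_1]$ and use Lemma~\ref{l:reg}(b) for each $p$. We obtain a $\tau$ for which both $\pi^g_\tau$ and $\pi^q_\tau$ give mass at most $\eta:=C\sigma^{-1/4}\log\sigma$ to the set of $p$ with $(p,\tau)$ irregular.

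Now take the Fourier transform in both variables, with $\operatorname{Im}k=\tau$. For regular $p$ we have $\hat g=B\hat q+\hat s/P$. Put $\varepsilon=e^{C\sigma\log\sigma}\|s\|_\tau$. By Lemma~\ref{l:reg}(a), Plancherel's theorem, and the choice of $\tau$,
\begin{align}
\|g\|_\tau&\le C\gamma\|q\|_\tau+2\varepsilon,\label{c1}\\
\re\langle q,g\rangle_\tau&\le-c\gamma\|q\|_\tau^2+\varepsilon\|q\|_\tau+\eta\|q\|_\tau\|g\|_\tau .\label{c2}
\end{align}
On the other hand, $v\ge0$ gives $\re\langle q,g\rangle_\tau\ge-\|f\|_\tau\|g\|_\tau$. Combine this with \eqref{c2}, insert \eqref{c1}, and use that $\eta$ is small. The result is
\[
\|q\|_\tau^2\le C(\varepsilon+\|f\|_\tau)\|q\|_\tau+C\varepsilon\|f\|_\tau .
\]
Thus $\|q\|_\tau\le C(\varepsilon+\|f\|_\tau)$, and \eqref{c1} finishes the proof.
\end{proof}

\begin{theorem}\label{t:UC}
Let $\Delta$ be a large integer, let $N\le e^\Delta$ be a multiple of $\Delta$, and let $t_0\in\Z$. Suppose that $\Omega\subset\T_N$ contains all sites with $\dist(t,t_0+\Delta\Z)\le\Delta^{15/16}$. Then for every $v:\T_N\to[0,1]$ and every $g\in\ell^2(\T_N)$,
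\[
\|g\|\le e^{C\Delta^{7/5}}\big(\|\one_\Omega g\|+\|Mg\|\big).
\]
\end{theorem}

\begin{proof}
We may take $t_0=0$. Put $f=Mg$ and $q=Kg=vg+f$, and extend these functions periodically in $t$. Let $\chi=\one_{[0,\Delta)}(t)$. We apply Lemma~\ref{l:carl} to $\chi g,\chi q,\chi f$, so that $s$ is given by \eqref{cut}.

For a given $h$, at most $2|h|$ values of $t$ contribute to \eqref{cut}. For these, both $t$ and $t-h$ lie within $|h|$ of $\{0,\Delta\}$. If $|h|\le\Delta^{15/16}$, the layer $t-h$ therefore lies in $\Omega$. Moreover,
\[
\|\one_\Omega q\|\le\|\one_\Omega g\|+\|f\|,\qquad\|q\|\le C\|g\|,\qquad e^{\tau|h|-\frac c2|h|^{3/2}}\le e^{C\tau^3}.
\]
Lemma~\ref{l:fact} gives
\[
\|s\|_\tau\le Ce^{\tau\Delta+C\tau^3}\big(\|\one_\Omega g\|+\|f\|+e^{-c\Delta^{45/32}}\|g\|\big).
\]
Here $\tau\le2\Delta^{2/5}$. Since $\|\chi g\|\le\|\chi g\|_\tau$, we conclude that
\[
\|\chi g\|\le e^{C\Delta^{7/5}}\big(\|\one_\Omega g\|+\|f\|+e^{-c\Delta^{45/32}}\|g\|\big).
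\]
Sum this over the $N/\Delta$ translates of $\chi$. Since $45/32>7/5$, the last term can be absorbed on the left.
\end{proof}

\section{A Wegner Estimate for Arbitrary Laws}

\begin{definition}\label{d:good}
Let $\ell\in\mathbb N$ and $0<m\le m_0$. A site $x$ is \emph{$(\ell,m)$-good} for $(E,v)$ if there is a real function $\varphi_x$, supported in $\Lambda_\ell(x)$, such that $r_x:=M_E\varphi_x-\delta_x$ satisfies
\[
\sum_ze^{m\max(|z-x|,\ell)}|r_x(z)|\le1,\qquad\text{and}\qquad\|\varphi_x\|_1\le e^{\sqrt\ell}.
\]
Otherwise $x$ is \emph{bad}.
\end{definition}

Goodness is a closed condition on $(E,v)$, and it depends on $v$ only in $\Lambda_\ell(x)$. For periodic $v$ it makes sense for sites of the torus. If $x$ is good and $u$ is bounded, then
\begin{equation}\label{param}
u(x)=\langle\varphi_x,Mu\rangle-\langle r_x,u\rangle .
\end{equation}

The next theorem states that if all bad sites lie in a small set, then a resonance is far less likely than a single bad site.

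\begin{theorem}\label{t:W}
Let $\ell$ be large, $E\in I_0$, and $\ell^{-1/10}\le m\le m_0$. Let $N\le\ell^{601}$ be a multiple of $\ell^{213}$, and let $v$ be i.i.d.\ on $\T_N$. Let $D\subset\T_N$ be a fixed union of $\ell$ cubes of radius $2\ell$. Denote by $\cX$ the set of configurations $v$ for which all sites outside $D$ are $(\ell,m)$-good. Then
\[
\bP\big(v\in\cX\text{ and }\|M^{-1}\|>e^{3\ell^{299}}\big)\le\ell^5e^{-\ell^2}.
\]
Here $\|M^{-1}\|=\infty$ if $M$ is singular.
\end{theorem}

\begin{proof}
Configurations take values in the support of the law of $v_0$, so $\cX$ is compact. Note that $|D|\le\ell^5$. Put
\[
n=\ell^{11},\qquad w=\ell^{200},\qquad\Delta=\ell^2nw=\ell^{213},\qquad\beta=e^{6\sqrt\ell}.
\]
Since $\ell(4nw+6\ell+1)<\Delta$, we can choose $t_0$ so that the nested sets
\[
\Omega_i=\{(x',t)\in\T_N:\dist(t,t_0+\Delta\Z)\le(2n-i)w\},\qquad0\le i\le n,
\]
are at distance greater than $\ell$ from $D$. Write $\|g\|_i=\|\one_{\Omega_i}g\|$ in this proof. Theorem~\ref{t:UC} gives
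\begin{equation}\label{UCi}
\|g\|\le e^{\ell^{299}}(\|g\|_i+\|Mg\|),\qquad0\le i\le n .
\end{equation}

\begin{step}
For $v\in\cX$, the operator $R=(M+\bfi\one_D)^{-1}$ exists and $1+\|R\|\le\beta/2$.
\end{step}

By \eqref{param} and the Schur test, there are operators $\Phi$ and $\mathcal E$, with $\Phi$ of range $\ell$, such that
\begin{equation}\label{Phi}
\one_{D^c}=\Phi M+\mathcal E,\qquad\|\Phi\|\le e^{2\sqrt\ell},\qquad\|\mathcal E\|\le C\ell^de^{-m\ell}\le e^{-\ell^{3/4}} .
\end{equation}
Let $(M+\bfi\one_D)u=f$. Taking the imaginary part of $\langle u,f\rangle$ gives $\|\one_Du\|^2\le\|u\|\|f\|$. Then \eqref{Phi} yields
\[
\|u\|\le Ce^{2\sqrt\ell}\big(\|f\|+\|u\|^{1/2}\|f\|^{1/2}\big).
\]
Hence $\|u\|\le Ce^{4\sqrt\ell}\|f\|$, which proves the claim.

\begin{step}
If $v\in\cX$, $i<n$, and $Mg$ is supported in $D$, then
\begin{equation}\label{contr}
\|g\|_{i+1}\le\beta^{-100}\big(\|g\|_i+\|Mg\|\big).
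\end{equation}
\end{step}

Let $\chi$ be the indicator of $\{\dist(t,t_0+\Delta\Z)\le(2n-i-\frac12)w\}$. Put $q=Kg$, and let $s$ be as in \eqref{cut}. Since $\chi Mg=0$ and $K=A^{-1}P$,
\[
M(\chi g)=K\chi g-\chi q=A^{-1}s .
\]
Write $s=s_1+s_2$, where $s_1$ collects the terms of \eqref{cut} with $|h|\le w/8$. Then $s_1$ is supported within distance $w/8+1$ of the jumps of $\chi$, and it involves $g$ and $q$ only on $\Omega_i$. Thus
\[
\|s_1\|\le C(\|g\|_i+\|Mg\|),\qquad\|s_2\|\le Ce^{-cw^{3/2}}\|g\|\le e^{-w}(\|g\|_i+\|Mg\|).
\]
The last inequality uses \eqref{UCi} and $w^{3/2}=\ell^{300}$.

Apply \eqref{Phi} to $\chi g$ and restrict to $\Omega_{i+1}$. The $\ell$-neighborhood of $\Omega_{i+1}$ is at distance at least $w/4$, in the variable $t$, from the support of $s_1$. By the decay of $A^{-1}$ in Lemma~\ref{l:fact},
\[
\|g\|_{i+1}\le Ce^{2\sqrt\ell-cw}(\|g\|_i+\|Mg\|)+e^{-\ell^{3/4}}\|g\|_i .
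\]
This implies \eqref{contr}.

\begin{step}
We define a nonincreasing sequence of integers that measures the multiplicity of a resonance.
\end{step}

Let $J:\C^D\to\ell^2(\T_N)$ be the inclusion. For $v\in\cX$ put
\[
\Psi_v=R_vJ,\qquad S_v=-\bfi-J^\top R_vJ,\qquad|\xi|_{i,v}=\|\Psi_v\xi\|_i\quad(\xi\in\C^D).
\]
The matrices $R_v$ and $S_v$ are complex symmetric, and
\begin{equation}\label{MPsi}
M\Psi_v=\bfi JS_v .
\end{equation}
Hence \eqref{contr} gives
\begin{equation}\label{contr2}
|\xi|_{i+1,v}\le\beta^{-100}\big(|\xi|_{i,v}+\|S_v\xi\|\big).
\end{equation}
Let $v,v'\in\cX$ agree outside $\Omega_i$, and put $W=v'-v$, so that $|W|\le1$. The resolvent identity gives
\begin{equation}\label{res}
\Psi_{v'}=\Psi_v+R_{v'}W\Psi_v,\qquad S_{v'}-S_v=-\Psi_{v'}^\top W\Psi_v .
\end{equation}
Therefore
\begin{equation}\label{comp}
|\xi|_{i,v'}\le\beta|\xi|_{i,v},\qquad|\eta^\top(S_{v'}-S_v)\xi|\le|\eta|_{i,v'}|\xi|_{i,v}.
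\end{equation}

For $v\in\cX$, let $\nu_i(v)$ be the largest dimension of a subspace $\cL\subset\C^D$ such that
\begin{equation}\label{nu}
|\eta^\top S_v\xi|\le\beta^{20}|\eta|_{i,v}|\xi|_{i,v}\qquad\text{for all }\xi\in\cL,\ \eta\in\C^D .
\end{equation}
For an arbitrary configuration $v$, put
\[
k_i(v)=\max\{\nu_i(v'):v'\in\cX,\ v'=v\text{ outside }\Omega_i\},\qquad\max\emptyset=0 .
\]
The sets $\{v\in\cX:\nu_i(v)\ge k\}$ are compact, so $k_i$ is measurable. It depends only on $v$ outside $\Omega_i$. Since $\Omega_{i+1}\subset\Omega_i$, we have $\nu_{i+1}\le\nu_i$ and
\[
\ell^5\ge k_0\ge k_1\ge\dots\ge k_n .
\]

\begin{step}
Condition on $v$ outside $\Omega_i$, and suppose that $k:=k_i\ge1$. Then $k_{i+1}<k$ with conditional probability at least $\ell^{-4}$.
\end{step}

Call $v\in\cX$ \emph{admissible} if it takes the given values outside $\Omega_i$. Call it a \emph{survivor} if in addition $\nu_{i+1}(v)=k$. Let $\mathcal S$ be the set of restrictions of survivors to the layer $\Omega_i\setminus\Omega_{i+1}$. Then $k_{i+1}=k$ exactly when the configuration in that layer belongs to $\mathcal S$. We may assume that $\mathcal S\ne\emptyset$.

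For a survivor $v$, choose a $k$-dimensional subspace $\cL_v$ satisfying \eqref{nu} at level $i+1$. For $\xi\in\cL_v$ we have $\|S_v\xi\|\le\beta^{21}|\xi|_{i+1,v}$. So \eqref{contr2} gives $|\xi|_{i+1,v}\le2\beta^{-100}|\xi|_{i,v}$, and hence
\begin{equation}\label{tiny}
|\eta^\top S_v\xi|\le\beta^{-70}|\eta|_{i,v}|\xi|_{i,v},\qquad\xi\in\cL_v,\ \eta\in\C^D .
\end{equation}

Fix one survivor $v^0$ and a nonzero $\xi_0\in\cL_{v^0}$. If $|\xi_0|_{i,v^0}$ were zero, then $S_{v^0}\xi_0=0$ by \eqref{tiny}. Then \eqref{MPsi} and \eqref{UCi} would give $\Psi_{v^0}\xi_0=0$, which is impossible. So we may normalize $|\xi_0|_{i,v^0}=1$. For every admissible $v$, the bounds \eqref{comp}, \eqref{tiny}, and \eqref{contr2} give
\begin{equation}\label{xi0}
|\xi_0|_{i,v}\le\beta,\qquad|\eta^\top S_v\xi_0|\le2|\eta|_{i,v},\qquad|\xi_0|_{i+1,v}\le\beta^{-90}.
\end{equation}

\smallskip\noindent{\it {\rm(a)} Every survivor satisfies $|\xi_0^\top S_v\xi_0|\le\beta^{-9}$.}
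Write $|\cdot|$ for the seminorm $|\cdot|_{i,v}$. We claim that $\xi_0$ is within distance $\beta^{-10}$ of $\cL_v$ in this seminorm. Suppose not, and consider $\xi'=\xi+z\xi_0$ with $\xi\in\cL_v$ and $z\in\C$. Then $|z|\le\beta^{10}|\xi'|$ and $|\xi|\le2\beta^{11}|\xi'|$. By \eqref{tiny} and \eqref{xi0},
\[
|\eta^\top S_v\xi'|\le(2\beta^{-59}+2\beta^{10})|\eta||\xi'| .
\]
So the $(k+1)$-dimensional space $\cL_v+\C\xi_0$ satisfies \eqref{nu} at level $i$. This contradicts $k_i=k$.

We can thus write $\xi_0=\xi+\xi''$ with $\xi\in\cL_v$, $|\xi''|\le\beta^{-10}$, and $|\xi|\le2\beta$. By the symmetry of $S_v$,
\[
|\xi_0^\top S_v\xi_0|\le|\xi_0^\top S_v\xi|+|(\xi'')^\top S_v\xi_0|\le2\beta^{-68}+2\beta^{-10}\le\beta^{-9}.
\]

\smallskip\noindent{\it {\rm(b)} There is a set $U\subset\Omega_i\setminus\Omega_{i+1}$ with $|U|\le(2\ell+1)^d$ such that, for every admissible $v$, the function $\psi_v:=\Psi_v\xi_0$ satisfies $\max_U|\psi_v|\ge\beta^{-2}$.}
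Choose $j_0\in\Omega_i$ with $|\psi_{v^0}(j_0)|\ge N^{-d/2}\ge\beta^{-1}$. The site $j_0$ is good for $v^0$, and the corresponding function $\varphi_{j_0}$ vanishes on $D$. Therefore
\[
\|R_{v^0}\delta_{j_0}-\varphi_{j_0}\|=\|R_{v^0}r_{j_0}\|\le\beta^{-90}.
\]
Evaluate the identity $\psi_{v^0}=\psi_v+R_{v^0}(v^0-v)\psi_v$ at $j_0$. Since $R_{v^0}$ is symmetric and $\|\psi_v\|_i\le\beta$,
\[
\beta^{-1}\le(1+e^{\sqrt\ell})\max_{\Lambda_\ell(j_0)\cap\Omega_i}|\psi_v|+\beta^{-89}.
\]
So the maximum is at least $\beta^{-2}$. By \eqref{xi0}, it is not attained in $\Omega_{i+1}$. We take $U=\Lambda_\ell(j_0)\cap(\Omega_i\setminus\Omega_{i+1})$.

\smallskip\noindent{\it {\rm(c)} For every element of $\mathcal S$ there is $j\in U$ such that changing the value at $j$ by at least $\delta_0$ produces a configuration outside $\mathcal S$.}
Extend the given element to a survivor $v$, and choose $j\in U$ with $|\psi_v(j)|\ge\beta^{-2}$. Suppose that the changed configuration extends to a survivor $v'$. Then $W=v'-v$ is supported in $\{j\}\cup\Omega_{i+1}$, and $|W(j)|\ge\delta_0$. From $\psi_v=\psi_{v'}-R_vW\psi_{v'}$ and \eqref{xi0},
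\[
\beta^{-2}\le\tfrac\beta2|\psi_{v'}(j)|+\beta^{-89}.
\]
Thus $|\psi_{v'}(j)|\ge\beta^{-3}$. Now \eqref{res} and \eqref{xi0} give
\[
|\xi_0^\top(S_{v'}-S_v)\xi_0|=|\psi_{v'}^\top W\psi_v|\ge\delta_0\beta^{-5}-\beta^{-180}>2\beta^{-9}.
\]
This contradicts (a).

\smallskip
Let $\mathbf v$ be the random configuration in the layer. Let $\mathbf v^j$ be obtained from it by resampling the value at $j$ independently. It has the same law as $\mathbf v$. By (c) and \eqref{nondeg},
\[
p_0\,\bP(\mathbf v\in\mathcal S)\le\sum_{j\in U}\bP(\mathbf v^j\notin\mathcal S)=|U|\,\bP(\mathbf v\notin\mathcal S).
\]
Hence $\bP(\mathbf v\notin\mathcal S)\ge p_0/(|U|+p_0)\ge\ell^{-4}$, as claimed.

\begin{step}
We complete the proof.
\end{step}

Divide the $n$ steps into $\ell^5$ blocks of length $\ell^6$. If $k_n\ge1$, then $k_i$ is constant and positive throughout some block. By Step~4,
\[
\bP(k_n\ge1)\le\ell^5(1-\ell^{-4})^{\ell^6}\le\ell^5e^{-\ell^2}.
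\]

Now let $v\in\cX$ and $k_n(v)=0$, so that $\nu_n(v)=0$. Then $S=S_v$ is invertible, because its kernel satisfies \eqref{nu}. By \eqref{MPsi}, $M$ is invertible and
\[
M^{-1}=R+\Psi S^{-1}\Psi^\top .
\]
Let $f$ be supported in $\Omega_n$, and put $\xi=S^{-1}\Psi^\top f$. Then $|\eta^\top S\xi|\le|\eta|_{n,v}\|f\|$ for all $\eta$. Since $\nu_n(v)=0$, this forces $|\xi|_{n,v}\le\beta^{-20}\|f\|$. Therefore $\|\one_{\Omega_n}M^{-1}\one_{\Omega_n}\|\le\beta$.

By \eqref{UCi}, $\|M^{-1}\one_{\Omega_n}\|\le e^{\ell^{299}}(\beta+1)$. The adjoint $\one_{\Omega_n}M^{-1}$ obeys the same bound. A second application of \eqref{UCi} gives $\|M^{-1}\|\le e^{3\ell^{299}}$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $v_+=(a+\alpha_-)^{-1}$ be the largest point in the support of $v_0$. Denote by $\widehat B_E(p)$ and $\widehat K_E(p)$, $p\in[-\pi,\pi]^d$, the full symbols of $B_E$ and $K_E$. The definition of $E_0$ says that $\widehat K_{E_0}(0)=v_+$. Since
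\[
\widehat B_E(0)-\widehat B_E(p)=\sum_{j\ne0}G_E(j)(1-\cos p\cdot j)
\]
and $G_E>0$, we have
\begin{equation}\label{bottom}
\widehat K_E(p)-\widehat K_E(0)\ge c\sum_{r=1}^d(1-\cos p_r).
\end{equation}

\subsection{Multiscale Analysis}
Let $L_0$ be a large integer, depending only on $d$ and $\mu$, and put
\[
\zeta=10^{-5},\qquad m_*=L_0^{-1/10},\qquad m_L=m_*(1+L^{-1/20}),\qquad I_*=[E_0,E_0+m_*].
\]

\beg\begin{theorem}\label{t:MSA}
For all integers $L\ge L_0$, all $E\in I_*$, and all $x\in\Z^d$,
\[
\bP\big(x\text{ is not }(L,m_L)\text{-good}\big)\le e^{-L^\zeta}.
\]
\end{theorem}

\begin{proof}
For $4L\le N\le5L$, restrict $v$ to a cube of side $N$ containing $\Lambda:=\Lambda_L(x)$, and regard it as a configuration on $\T_N$.

\smallskip\noindent{\it Reduction to the torus.} Suppose that a real solution of $Mu=\delta_x$ on $\T_N$ satisfies
\begin{equation}\label{torus}
\|u\|_\infty\le e^{\sqrt L/2},\qquad|u(z)|\le\exp\big(L^{2/3}-m'|z-x|_N\big),
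\end{equation}
where $m_L+L^{-1/4}\le m'\le m_0$. We claim that $x$ is then $(L,m_L)$-good. Extend $u$ periodically and take $\varphi_x=\one_\Lambda u$. Then $\|\varphi_x\|_1\le e^{\sqrt L}$, and
\[
r_x(z)=\begin{cases}-\sum_{z'\notin\Lambda}K(z-z')u(z'),&z\in\Lambda,\\ \phantom{-}\sum_{z'\in\Lambda}K(z-z')u(z'),&z\notin\Lambda.\end{cases}
\]
In the first case, $|z-z'|+|z'-x|_N\ge L$ because $N\ge4L$. In the second case, $|z'-x|_N=|z'-x|$. By \eqref{Kdecay},
\[
|r_x(z)|\le C\exp\big(L^{2/3}-m'\max(|z-x|,L)\big),
\]
and the claim follows.

\smallskip\noindent{\it Initial scales: $L_0\le L\le L_0^{600}$.} Take $N=4L$ and $\rho=\lfloor L_0^{1/40}\rfloor$. By \eqref{nondeg} and Chernoff's bound, the following holds outside an event of probability $N^de^{-c\rho^d}\le e^{-L^\zeta}$. Every cube $Q\subset\T_N$ of side $\rho$ contains at least $p_0\rho^d/2$ sites with $v_+-v_j\ge\delta_0$. The Poincar\'e inequality on $Q$ then gives
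\[
\sum_Q|u|^2\le C\rho^2\Big(\sum_{\text{edges of }Q}|\nabla u|^2+\sum_Q(v_+-v)|u|^2\Big).
\]
Sum over all $Q$, and use \eqref{bottom} together with $\widehat K_E(0)\ge v_+-Cm_*$. This yields $M_E\ge cL_0^{-1/20}$ on $\T_N$.

Let $m'=4m_*$. By \eqref{Kdecay}, conjugation by $e^{m'|\cdot-x|_N}$ changes $M_E$ by at most $Cm'=O(L_0^{-1/10})$ in norm. Hence $|M^{-1}(z,x)|\le CL_0^{1/20}e^{-m'|z-x|_N}$, which implies \eqref{torus}.

\smallskip\noindent{\it Induction step: $L>L_0^{600}$.} Put $\ell=\lfloor L^{1/600}\rfloor\ge L_0$, and let $N$ be a multiple of $\ell^{213}$. Here good means $(\ell,m_\ell)$-good. Sites at mutual distances greater than $2\ell$ are good or bad independently. By the induction hypothesis, the probability that there are $\ell$ such bad sites is at most
\[
N^{d\ell}e^{-\ell^{1+\zeta}}\le e^{-\ell}.
\]
Otherwise the bad sites are covered by a union $D$ of $\ell$ cubes of radius $2\ell$. There are at most $N^{d\ell}$ such sets, and we apply Theorem~\ref{t:W} to each of them. Thus, outside an event of probability $2e^{-\ell}\le e^{-L^\zeta}$, the bad sites lie in such a set $D$ and $\|M^{-1}\|\le e^{3\ell^{299}}$.

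It remains to prove the decay of $u=M^{-1}\delta_x$. Put $m'=m_\ell-1/\ell$ and $r=\ell^{300}$. Then $m'\ge m_L+L^{-1/4}\ge\ell^{-1/10}$. Let
\[
\mathcal R=[0,\ell]\cup\{|z-x|_N:z\in D\},\qquad\mathcal U=\{s\ge0:\dist(s,\mathcal R)\le r\},
\]
so that $|\mathcal U|\le3\ell r$. The function
\[
\vartheta(s)=|[0,s]\setminus\mathcal U|+\min(\dist(s,\mathcal R),r)
\]
is $1$-Lipschitz and satisfies $\vartheta(s)\ge s-3\ell r$. Let $F$ be the maximum of $e^{m'\vartheta(|z-x|_N)}|u(z)|$ over the torus, and let $z$ be a point where it is attained.

If $|z-x|_N\notin\mathcal R$, then $z$ is good and $\langle\varphi_z,Mu\rangle=0$. So \eqref{param} gives $F\le e^{-(m_\ell-m')\ell}F=F/e$, which is impossible. Hence $|z-x|_N\in\mathcal R$.

Let $\mathcal U_0$ be the component of $\mathcal U$ containing $|z-x|_N$. Let $\chi$ be the indicator of the shell $\{z':|z'-x|_N\in\mathcal U_0\}$, and put $\vartheta_0=\vartheta(|z-x|_N)$. At each positive endpoint of $\mathcal U_0$ we have $\vartheta=\vartheta_0+r$. So if $\chi(z_1)\ne\chi(z_2)$, then
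\[
\vartheta(|z_2-x|_N)\ge\vartheta_0+r-|z_1-z_2|_N .
\]
By \eqref{Kdecay}, it follows that $\|[K,\chi]u\|_\infty\le CFe^{-m'(\vartheta_0+r)}$. Now $\chi u=M^{-1}(\chi\delta_x+[K,\chi]u)$, and $\vartheta_0=0$ if $\chi\delta_x\ne0$. Therefore
\[
F\le e^{3\ell^{299}}\big(1+CN^{d/2}e^{-m'r}F\big).
\]
This gives $F\le2e^{3\ell^{299}}$, and \eqref{torus} follows.
\end{proof}

\subsection{Elimination of the Energy}
Put $\|g\|_{(x)}^2=\sum_z(1+|z-x|)^{-4}|g(z)|^2$.

\begin{lemma}\label{l:elim}
For large $L$ and $x\in\Z^d$, there is an event $\mathcal O_L(x)$ of probability at least $1-\exp(-L^{\zeta^2/3})$ on which the following holds. If $E\in I_*$, $g\in\ell^2(\Z^d)$, and $M_Eg=0$ on $\Lambda_{7L}(x)$, then at least one of the following is true:
\begin{align}
|g(x)|&\le e^{-L^\zeta/5}\|g\|_{(x)},\label{alt1}\\
|g(y)|&\le e^{-m_*L/3}\|g\|_{(x)}\quad\text{whenever }3L\le|y-x|\le5L.\label{alt2}
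\end{align}
\end{lemma}

\begin{proof}
Put $\Lambda=\Lambda_L(x)$, $\varepsilon=e^{-L^\zeta/4}$, $\ell=\lfloor L^{\zeta/2}\rfloor$, and $\mathcal A=\{y:2L\le|y-x|\le6L\}$. Let $M_E^\Lambda$ be the restriction of $M_E$ to $\ell^2(\Lambda)$. By \eqref{mono}, each of its ordered eigenvalues decreases in $E$ at a rate of at least $c$. So the set
\[
\mathcal B=\{E\in I_*:\|(M_E^\Lambda)^{-1}\|>1/\varepsilon\}
\]
lies within distance $C\varepsilon$ of at most $|\Lambda|$ points $E_k\in I_*$. These can be chosen as measurable functions of $v|_\Lambda$. Let $\mathcal O_L(x)$ be the event that
\begin{itemize}
\item the set of $E\in I_*$ at which $x$ is not $(L,m_L)$-good has measure less than $\varepsilon^2$, and
\item every $y\in\mathcal A$ is $(\ell,m_\ell)$-good at every $E_k$.
\end{itemize}
By Theorem~\ref{t:MSA}, Fubini's theorem, and Markov's inequality, the first condition fails with probability at most $\varepsilon^2$. The cubes $\Lambda_\ell(y)$, $y\in\mathcal A$, are disjoint from $\Lambda$, so the second fails with probability at most $CL^{2d}e^{-\ell^\zeta}$. This proves the probability bound.

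Suppose that $E\notin\mathcal B$. Choose $E'$ with $|E-E'|\le\varepsilon^2$ at which $x$ is $(L,m_L)$-good. Then $\|(M_{E'}^\Lambda)^{-1}\|\le2/\varepsilon$. Since $M_{E'}^\Lambda\varphi_x=\delta_x+\one_\Lambda r_x$, we get $\|\varphi_x\|\le4/\varepsilon$. On $\Lambda$ we have $M_{E'}g=(K_{E'}-K_E)g$. Hence \eqref{param} and \eqref{Kdecay} give
\[
|g(x)|\le CL^4(\varepsilon+e^{-m_*L})\|g\|_{(x)},
\]
which implies \eqref{alt1}.

Suppose instead that $|E-E_k|\le C\varepsilon$ for some $k$. For $y\in\mathcal A$, take $\varphi_y$ and $r_y$ at the energy $E_k$. The function
\[
M_E\varphi_y-\delta_y=r_y+(K_E-K_{E_k})\varphi_y
\]
has weighted norm, in the sense of Definition~\ref{d:good}, at most $1+C\varepsilon e^{2\ell}\le2$. Therefore
\[
|g(y)|\le2\sup_ze^{-m_*\max(|z-y|,\ell)}|g(z)|,\qquad y\in\mathcal A .
\]
Put $W(z)=(L+|z-x|)^{-2}\exp\big(\tfrac{m_*}2\dist(z,\mathcal A^c)\big)$ and $F=\sup W|g|$. The function $\log W$ is $\frac34m_*$-Lipschitz. So $W|g|\le2e^{-m_*\ell/4}F\le F/2$ on $\mathcal A$, while $W|g|\le\|g\|_{(x)}$ off $\mathcal A$. Hence $F\le\|g\|_{(x)}$, and \eqref{alt2} follows.
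\end{proof}

\subsection{Localization}
We take $\delta=m_*/2$.

\begin{proof}[Proof of Theorem~\ref{main}]
{\it Proof of Part {\rm(i)}.} For $E<E_0$, the operator $\alpha+T_E$ on $\ell^2(Y)$ is bounded below by $\alpha_-+c_E-\sum_{j\ne0}G_E(j)>0$. By \eqref{dom},
\begin{equation}\label{krein}
(H_\omega-E)^{-1}=(-\Delta-E)^{-1}+\cG_E\big((\alpha+T_E)|_{\ell^2(Y)}\big)^{-1}\cG_E^* .
\end{equation}
Thus $H_\omega\ge E_0$.

Let $E\in I$. By \eqref{mono}, \eqref{bottom}, and the smallness of $m_*$, the number $v_+$ lies in the range of $\widehat K_E$. Almost surely, there are arbitrarily large cubes on which $v$ is arbitrarily close to $v_+$. So there are unit vectors $g$ with $\|M_Eg\|$ arbitrarily small. For such a vector put
\[
q=vg,\qquad u=\sum_j(B_EM_Eg)_jb_j+\cG_Eq .
\]
On $Y$ we have $(\alpha+T_E)q=g-B_Evg=B_EM_Eg$, so $u\in\dom(H_\omega)$. Moreover, $\|(H_\omega-E)u\|\le C\|M_Eg\|$. Since $q=K_Eg-M_Eg$, we also have $\|u\|\ge c-C\|M_Eg\|$. Hence $E\in\sigma(H_\omega)$.

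\smallskip
{\it Proof of Part {\rm(iii)}.} Let $H_n$ be obtained from $H_\omega$ by setting $\alpha_j=\infty$, that is, $v_j=0$, outside $\Lambda_n(0)$. Then $H_n\ge E_0$. By \eqref{krein}, the negative spectrum of $H_n$ consists of finitely many eigenvalues of finite multiplicity. For $E=E_0-1$, the inverse in the last term of \eqref{krein} equals
\[
v^{1/2}(1-v^{1/2}B_Ev^{1/2})^{-1}v^{1/2},
\]
and $v_+\|B_E\|<1$. So $H_n\to H_\omega$ in the strong resolvent sense.

Let $\{\psi_k\}$ be an orthonormal basis of eigenfunctions for the spectral subspace of $H_n$ in $I_*$. Let $g_k$ be the vectors from Lemma~\ref{l:red}, and put
\[
Q_n(x,y)=\sum_k|g_k(x)||g_k(y)| .
\]
That lemma gives $Q_n\le C$ and, since $d<4$, also $\sum_k\|g_k\|_{(x)}^2\le C$.

Suppose that $L=\lfloor|x-y|/4\rfloor$ is large and that $\Lambda_{7L}(x)\subset\Lambda_n(0)$. On $\mathcal O_L(x)$, either alternative of Lemma~\ref{l:elim} gives $|g_k(x)||g_k(y)|\le e^{-L^\zeta/6}\|g_k\|_{(x)}^2$. Hence
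\[
\limsup_{n\to\infty}Q_n(x,y)\le Q(x,y):=C\big(e^{-L^\zeta/6}+\one_{\mathcal O_L(x)^c}\big).
\]
For the remaining pairs $(x,y)$, set $Q(x,y)=C$.

Since $\|\chi_x\psi_k\|\le C\sum_ze^{-c|x-z|}|g_k(z)|$, strong resolvent convergence and Fatou's lemma yield
\[
\|\chi_xf(H_\omega)\chi_y\|\le C\sum_{z,z'}e^{-c|x-z|-c|y-z'|}Q(z,z')
\]
for all $f\in C_c((-\infty,E_0+m_*))$ with $|f|\le1$. This bounds the total variation of the associated spectral measures on $(-\infty,E_0+m_*)$. So the same estimate holds for $f\one_I$ with any Borel function $|f|\le1$. Taking expectations proves the first bound in (iii), with $\theta=\zeta^2/4$. The second follows by summation.

\smallskip
{\it Proof of Part {\rm(ii)}.} By \eqref{krein}, the operators $\chi_x(H_\omega-E)^{-1}$, $E<E_0$, are compact. Part (iii) and the RAGE theorem \cite[Section 5.2]{Te} therefore show that, almost surely, the range of each $\one_I(H_\omega)\chi_y$ lies in the pure point subspace. These ranges span the spectral subspace of $I$.

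By the Borel--Cantelli lemma, almost surely and for every $x$, the event $\mathcal O_L(x)$ occurs for all large $L$. Let $\psi=\cG_E(vg)$ be an eigenfunction with $E\in I$, and choose $x$ with $g(x)\ne0$. Then \eqref{alt1} fails for all large $L$, so \eqref{alt2} holds. Taking $L=\lfloor|y-x|/4\rfloor$, we obtain
\[
|g(y)|\le C_\psi e^{-m_*|y|/15}.
\]
Since $G_E$ decays exponentially, uniformly for $E\in I$, it follows that $\|\chi_y\psi\|\le C_\psi e^{-m|y|}$ with $m=m_*/15$.
\end{proof}

\end{document}
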